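# Direct products of finitely presented groups indexed by a monoid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-trivial finitely presented group isomorphic to its own direct square, answering a question of Hirshon. More generally, a commutative monoid is represented by a computable sequence of finitely presented groups under direct product iff it is conical and recursively presented. In particular, every finitely generated commutative semigroup is represented. The proof uses the principle, also used by Apps for trim partitions, that a compact open subset of a suitably built Stone space is determined by a monoid-valued measure. We transfer this measure to a subshift of finite type, and attach a finitely presented group to each clopen subset. One corollary is a finitely presented group isomorphic to its cube but not to its square.

## 1. Introduction

Tyrer Jones [20] constructed a non-trivial finitely generated group satisfying

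$$G\cong G\times G, \tag{1.1}$$

and later [21] a finitely generated group satisfying

$$G\cong G\times G\times G,\qquad G\not\cong G\times G. \tag{1.2}$$

Meier [15] gave further solutions of (1.1). Whether (1.1) has a non-trivial *finitely presented* solution is a long-standing question, usually attributed to Hirshon; see [3, 12]. The closest results known to us are due to Baumslag and Miller [3], who found a non-trivial finitely presented group mapping onto its direct square, and to Hirshon [11], who found finitely generated groups $G\cong G\times B$ with $B$ non-trivial and finitely presented.

Much more is known for countable structures. Corner [7] solved (1.2) in countable abelian groups. Ketonen [13] proved that every countable commutative semigroup embeds in the semigroup of isomorphism types of countable Boolean algebras under direct product.

This paper answers Hirshon's question and proves the analogue of Ketonen's theorem for finitely presented groups.

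One step resembles a method from Apps's study [1] of trim partitions. He builds a Stone space by repeatedly subdividing finitely many typed cells, assigns a monoid-valued measure to each compact open set, and shows by Vaught's theorem that sets of equal measure are homeomorphic in a way that respects the types. We use the more general measures of Dobbertin [9] to turn the relations of a monoid into homeomorphisms. There are two further tasks: to turn these homeomorphisms into isomorphisms of finitely presented groups, and to show that every isomorphism between the groups preserves the measure.

In Section 2 we represent the monoid by clopen subsets of a subshift of finite type. In Section 3 we attach to the subshift a commutative ring whose direct factors remember their measures. In Section 4 we obtain:

**Central embedding (Theorem 4.1, weak version).** Let $\Gamma$ be a finitely presented group. Every torsion-free finitely presented commutative $\Gamma$-ring lies in the centre of a finitely presented ring to which the action of $\Gamma$ extends.

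In Section 5 we pass from rings to groups, and in Section 6 we deduce:

**Existence (Theorem 6.1).** A commutative monoid with a given generating sequence is represented by a computable sequence of finitely presented groups iff it is conical and recursively presented.

**Direct powers (Corollary 6.3).** Both (1.1) and (1.2) have non-trivial finitely presented solutions.

### 1.1. Background: Boolean powers and equidecomposability

The Boolean power of a finite group over a compact Stone space $X$ is the group of continuous functions from $X$ to that group. It takes disjoint unions to direct products, so the Cantor set yields a solution of (1.1). Boolean powers of finite groups are locally finite, however. Our groups are finitely presented substitutes for them.

Monoids have been represented by equidecomposability of clopen sets before, notably by Ara and Exel [2] for finitely generated conical monoids and by Wehrung [23] for countable conical refinement monoids. Theorem 2.5 is a version of this for recursively presented monoids and subshifts of finite type.

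The passage from finitely presented rings to finitely presented groups rests on a theorem of Krstić and McCool [14]. This strategy is not new: as we understand it, it also appears in the recent work [17] on the Boone–Higman conjecture, on which we do not rely.

### 1.2. Notation; monoid definitions

Maps act on the left, and $[g,h]=ghg^{-1}h^{-1}$. Rings have an identity. A ring is *finitely presented* if it is so as an associative $\mathbb Z$-algebra, and *torsion-free* if its additive group is. Tensor products are over $\mathbb Z$. A *Stone space* is a second countable, locally compact, totally disconnected Hausdorff space. We abbreviate "recursively enumerable" to r.e.

A commutative monoid $M$ is *conical* if $a+b=0$ implies $a=b=0$. It is a *refinement monoid* if, whenever $\sum_i a_i=\sum_j b_j$ (finite non-empty sums), there are $c_{ij}$ with $a_i=\sum_jc_{ij}$ and $b_j=\sum_ic_{ij}$. We use the following result of Dobbertin [9] and Wehrung [22]: *every countable conical commutative monoid embeds in a countable conical refinement monoid.*

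Suppose $M$ has a given finite or infinite generating sequence $(x_i)$. Then $M$ is *recursively presented* if the set of valid relations $\sum a_ix_i=\sum b_ix_i$ is r.e. Groups $(G_i)$ *represent* $M$ if, for all finitely supported sequences of natural numbers $(a_i)$ and $(b_i)$,
$$\prod G_i^{a_i}\cong\prod G_i^{b_i}\iff \sum a_ix_i=\sum b_ix_i .$$

## 2. Measures on Stone spaces: definitions, examples and basic properties

### 2.1. Definitions and examples

**Definition 2.1.** A *measure* on a Stone space is a map $\mu$ from its compact open sets to a commutative monoid, with $\mu(\emptyset)=0$ and $\mu(U\sqcup V)=\mu(U)+\mu(V)$. It is a *V-measure* if also:

- **V1** $\mu(U)=0$ only when $U=\emptyset$;
- **V2** if $\mu(U)=a+b$, then $U=U_1\sqcup U_2$ with $\mu(U_1)=a$ and $\mu(U_2)=b$.

An *isomorphism* of measured spaces is a measure-preserving homeomorphism.

**Example 2.2.** For a trim partition indexed by a poset or PO system $P$, Apps [1, §3] measures a compact open set by the formal sum $\sum n_p.p$ of the types in a minimal decomposition into trim sets. For these sums $x=3x$ implies $x=2x$, so (1.2) requires more general monoids.

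### 2.2. Basic properties

We use Vaught's theorem in the form given in [18, 1.1.3] and [1, Theorem 3.1].

**Theorem 2.3 (Vaught).** *Let $X,X'$ be compact Stone spaces and $\sim$ a relation between their clopen sets. Suppose that $X\sim X'$, and that the following hold together with their symmetric counterparts:*

*(i) $U\sim\emptyset$ implies $U=\emptyset$;*

*(ii) if $U\sim V_1\sqcup V_2$, then $U=U_1\sqcup U_2$ with $U_i\sim V_i$.*

*Then there is a homeomorphism $h:X\to X'$ such that every clopen subset of $X$ is a finite disjoint union of clopen sets $U$ with $U\sim hU$.*

The next result is due to Dobbertin [9]. We prove it in the manner of [1, Theorems 3.5 and 5.5].

**Proposition 2.4.** *Let $M'$ be a countable conical refinement monoid. For each $m\in M'$ there is a compact Stone space $X_m$ with a V-measure of total value $m$, unique up to isomorphism. Moreover $X_m\sqcup X_n\cong X_{m+n}$.*

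*Proof.* Take $X_0=\emptyset$. For $m\ne0$ we build finite sets $Z_n$ of cells, each having a type in $M'-\{0\}$. The set $Z_0$ has one cell, of type $m$. Each cell of $Z_n$ has one or two children in $Z_{n+1}$, whose types add up to its own.

A *task* consists of a subset $S$ of some $Z_n$ and a decomposition $a+b$ of its total type. There are countably many tasks, and we schedule them so that each is treated at some later stage. Suppose that the descendants of $S$ at that stage have types $c_i$. By refinement, $c_i=a_i+b_i$ with $\sum a_i=a$ and $\sum b_i=b$. Give the $i$th descendant children of types $a_i$ and $b_i$, omitting zeros, and give every other cell one child. Adding types defines a V-measure on $X_m=\varprojlim Z_n$.

For two such spaces, equality of measure satisfies the hypotheses of Theorem 2.3, and the resulting homeomorphism preserves measure. Finally, $X_m\sqcup X_n$ satisfies V1 by conicality and V2 by refinement, so uniqueness gives the last assertion. ∎

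### 2.3. Invariant measures on subshifts

For a finite set $\Sigma$, a countable group $\Gamma$ acts on $\Sigma^\Gamma$ by $(\gamma x)(\eta)=x(\gamma^{-1}\eta)$. A *subshift of finite type* is a set $\bigcap_{\gamma\in\Gamma}\gamma O$ with $O\subseteq\Sigma^\Gamma$ clopen.

We need Higman's theorem [10] in the following form: *if $P$ is an r.e. subgroup of a finitely generated free group $F$, then $F$ embeds in a finitely presented group having a finitely generated subgroup whose intersection with $F$ is $P$.*

**Theorem 2.5.** *Let $M$ be a conical, recursively presented commutative monoid, and let $m_0=0,m_1,m_2,\ldots$ be a computable list of all finite sums of its generators. There are an infinite finitely presented group $\Gamma$, a subshift of finite type $K\subseteq\Sigma^\Gamma$ and a computable sequence of clopen sets $U_i\subseteq K$ such that:*

*(i) for every $\Gamma$-invariant measure $\lambda$ on $K$, the rule $m_i\mapsto\lambda(U_i)$ defines a monoid homomorphism on $M$;*

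*(ii) for some $\Gamma$-invariant measure $\nu$, this homomorphism is injective.*

*Proof.* Let $\mathcal T$ be the r.e. set of triples $\tau=(i_1,i_2,i_3)$ with $m_{i_1}+m_{i_2}=m_{i_3}$. Embed $M$ in a countable conical refinement monoid $M'$.

**Step 1: realising the relations.** Let $\Omega$ be the disjoint union of countably infinitely many copies of each $X_m$ $(m\in M)$. Doubling $\Omega$, or adding or removing one summand, does not change its isomorphism type. Let $Y$ be the disjoint union of four copies of $\Omega$, three of which we call $A_1$, $A_2$ and $B$. Put $A=A_3=A_1\sqcup A_2$.

Say that a pair $(A',B')$ of clopen subsets of $Y$ has *type* $m$ if $A'\cap B'\cong X_m$ and the other three regions determined by $A'$ and $B'$ are isomorphic to $\Omega$. Any two pairs of the same type are related by an automorphism of $Y$. Choose automorphisms of $Y$ as follows.

- For $l=1,2,3$, choose $a_l$ with $a_lA=A_l$, taking $a_3=1$.
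- Choose $t_i$ so that $t_iB$ is the union of $B$ and a summand $X_{m_i}$ of $A$, taking $t_0=1$. Then $(A,t_iB)$ has type $m_i$.
- For $\tau\in\mathcal T$, choose $r_\tau$ so that $r_\tau B$ is the union of $B$, a summand $X_{m_{i_1}}$ of $A_1$ and a summand $X_{m_{i_2}}$ of $A_2$.

The pair $(A_l,r_\tau B)$ has type $m_{i_l}$ for $l=1,2,3$; for $l=3$ this is Proposition 2.4. So there are automorphisms $h_{\tau,l}$ with
$$h_{\tau,l}A=a_lA,\qquad h_{\tau,l}t_{i_l}B=r_\tau B. \tag{2.1}$$

**Step 2: the group $\Gamma$.** Let $F$ be free of rank two. Choose a subgroup $F_0$ with a computable free basis labelled by the symbols $a_1$, $a_2$, $t_i$ $(i\geq1)$, $r_\tau$ and $h_{\tau,l}$ $(\tau\in\mathbb N^3)$. It acts on $Y$ by Step 1, the symbols with $\tau\notin\mathcal T$ acting trivially. This action need not be computable. The subgroups
$$P=\langle a_l^{-1}h_{\tau,l}\rangle,\qquad Q=\langle r_\tau^{-1}h_{\tau,l}t_{i_l}\rangle\qquad(\tau\in\mathcal T,\ l=1,2,3)$$
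are r.e., and stabilise $A$ and $B$ respectively. Apply Higman's theorem to each and amalgamate over $F$. This gives a finitely presented group $\Gamma$ with finitely generated subgroups $\Gamma_1=F$, $\Gamma_2$ and $\Gamma_3$ such that $\Gamma_2\cap F=P$ and $\Gamma_3\cap F=Q$.

Let $\widetilde Y=\Gamma\times_{F_0}Y$ be the induced space, which is the disjoint union of the translates $\gamma Y$ $(\gamma\in\Gamma/F_0)$. The measure on $Y$ extends to a $\Gamma$-invariant measure $\mu$ on $\widetilde Y$. Adjoin a new absorbing element $\infty$ to $M'$, and give every non-compact clopen set the value $\infty$. Then $\mu$ is additive and invariant on all clopen sets.

Put $D_1=\Gamma_1Y$, $D_2=\Gamma_2A$ and $D_3=\Gamma_3B$. Since $\Gamma_2\cap F=P$ stabilises $A$, the intersection of $D_2$ with any $\gamma Y$ is empty or a single translate of $A$, and $D_1\cap D_2=A$. The same applies to $D_3$ and $B$. In particular, each $D_k$ is clopen.

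**Step 3: the subshift.** Let $\Sigma=\{0,1\}^3$. Let $D_k^\flat$ be the set of $x\in\Sigma^\Gamma$ such that $x(1)$ has $k$th coordinate $1$. There is a unique equivariant map $\pi:\widetilde Y\to\Sigma^\Gamma$ with $\pi^{-1}D_k^\flat=D_k$ for each $k$, and it is continuous. Put $A^\flat=D_1^\flat\cap D_2^\flat$ and $B^\flat=D_1^\flat\cap D_3^\flat$. Consider the finitely many conditions
$$gD_k^\flat=D_k^\flat,\qquad A^\flat=a_1A^\flat\sqcup a_2A^\flat,\qquad A^\flat\cap B^\flat=\emptyset, \tag{2.2}$$
where $k=1,2,3$ and $g$ runs through a finite generating set of $\Gamma_k$. Let $O$ be the clopen set of points at which none of these conditions fails, and let $K=\bigcap_\gamma\gamma O$. The corresponding conditions hold in $\widetilde Y$, so $\pi\widetilde Y\subseteq K$. From now on we intersect all sets with $K$, so that (2.2) holds.

Put $U_i=A^\flat\cap t_iB^\flat$. By (2.2), $P$ stabilises $A^\flat$ and $Q$ stabilises $B^\flat$. Hence (2.1) holds for these two sets, and
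$$h_{\tau,l}U_{i_l}=a_lA^\flat\cap r_\tau B^\flat .$$
The right-hand set for $l=3$ is the disjoint union of those for $l=1,2$. So every invariant measure satisfies $\lambda(U_{i_1})+\lambda(U_{i_2})=\lambda(U_{i_3})$ for $\tau\in\mathcal T$. Also $U_0=\emptyset$, and $m_i=m_j$ implies $(i,0,j)\in\mathcal T$. This proves (i).

For (ii), let $\nu(U)=\mu(\pi^{-1}U)$. Then $\nu(U_i)=\mu(A\cap t_iB)=m_i$. ∎

## 3. Subshifts and rigid commutative rings

A homeomorphism between clopen subsets of $K$ need not preserve measure. We therefore place over each point a ring from which its orbit can be recovered.

By a *hypergraph* $\mathcal H$ we mean a set of vertices covered by finite subsets, called edges, such that each edge has at least three vertices and distinct edges share at most one. Write $z_E=\prod_{v\in E}z_v$. For a commutative ring $k$, let $k[\mathcal H]$ be the polynomial ring over $k$ in the variables $z_v$, modulo the monomials $z_E$ for all edges $E$. Let $\mathfrak m$ be the ideal generated by the variables.

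The following is an easy case of the rigidity of Stanley–Reisner rings; compare [5].

**Lemma 3.1.** *For each ring isomorphism $\theta:\mathbb F_2[\mathcal H]\to\mathbb F_2[\mathcal H']$ there is a hypergraph isomorphism $\varphi:\mathcal H\to\mathcal H'$ with $\theta(z_v)\equiv z_{\varphi(v)}$ modulo $\mathfrak m^2$ for all $v$.*

*Proof.* A *transversal* is a set of vertices meeting every edge. As edges are finite, every transversal contains a minimal one. The minimal primes of $\mathbb F_2[\mathcal H]$ are therefore the ideals $(z_v\mid v\in S)$, for $S$ a minimal transversal.

Let $v\neq w$, and choose an edge $E$ containing $v$. The set $(E-\{v\})\cup\{w\}$ contains no edge, so its complement contains a minimal transversal. This transversal contains $v$ and omits $w$.

It follows that $\mathfrak m$ is the sum of the minimal primes, and so is preserved by $\theta$. The space $\mathfrak m/\mathfrak m^2$ has basis $(z_v)$, and the lines $\mathbb F_2z_v$ are exactly the minimal non-zero intersections of images of minimal primes. Hence $\theta(z_v)\equiv z_{\varphi(v)}$ for a bijection $\varphi$ preserving minimal transversals. The edges are the minimal sets meeting every minimal transversal, so $\varphi$ preserves edges. ∎

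Call a commutative ring with a $\Gamma$-action a *finitely presented commutative $\Gamma$-ring* if it is the quotient of a polynomial ring $\mathbb Z[\gamma b\mid\gamma\in\Gamma,\ b\in\Delta]$, with $\Delta$ finite, by the ideal generated by finitely many $\Gamma$-orbits of polynomials. Write $C(K,\mathbb Z)$ for the ring of locally constant integer functions on $K$, and $e_V$ for the characteristic function of a clopen set $V$.

**Theorem 3.2.** *Let $\Gamma$ be a non-trivial finitely generated group and $K\subseteq\Sigma^\Gamma$ a subshift of finite type. There is a torsion-free finitely presented commutative $\Gamma$-ring $C$, containing $C(K,\mathbb Z)$ equivariantly, with the following property. If $(V_p)$ and $(V_q')$ are finite families of clopen subsets of $K$ and*
$$\prod_pe_{V_p}(C/2C)\cong\prod_qe_{V'_q}(C/2C)$$
*as rings, then $\sum_p\nu(V_p)=\sum_q\nu(V'_q)$ for every $\Gamma$-invariant measure $\nu$.*

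*Proof.* **Step 1: hypergraphs.** Let $g_1,\ldots,g_r$ be non-identity generators of $\Gamma$. We use edges of *kinds* $j^-$, $j^+$ $(1\le j\le r)$ and $a\in\Sigma$. Let $J$ be the disjoint union of $\{0,\ldots,r\}$ and of a finite set $J_k$ for each kind $k$. Define subsets of $\Gamma\times J$ by
$$\begin{aligned}
E(\gamma,j^-)&=\{(\gamma,0),(\gamma,j)\}\cup(\{\gamma\}\times J_{j^-}),\\
E(\gamma,j^+)&=\{(\gamma,j),(\gamma g_j,0)\}\cup(\{\gamma\}\times J_{j^+}),\\
E(\gamma,a)&=\{(\gamma,0)\}\cup(\{\gamma\}\times J_a).
\end{aligned}$$
Choose the $J_k$ so that sets of different kinds have different sizes, all at least three. For $x\in K$, let $\mathcal H_x$ have edges $E(\gamma,j^\pm)$ and $E(\gamma,x(\gamma))$, for all $\gamma$ and $j$, and let its vertex set be their union.

An isomorphism $\varphi:\mathcal H_x\to\mathcal H_y$ preserves kinds. It also preserves the *base vertices* $(\gamma,0)$, since these are the vertices lying both on an edge with kind in $\Sigma$ and on another edge. There is a unique edge of kind $j^-$ through $(\gamma,0)$. A unique edge of kind $j^+$ meets it in a non-base vertex, and the base vertex of that edge is $(\gamma g_j,0)$. So if $\varphi(1,0)=(\eta,0)$, then $\varphi(\gamma,0)=(\eta\gamma,0)$ for all $\gamma$. Comparing the edges with kinds in $\Sigma$ gives
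$$\varphi(1,0)=(\eta,0)\implies y=\eta x. \tag{3.1}$$

**Step 2: the ring.** Let $e_{\gamma,a}$ be the characteristic function of $\{x\mid x(\gamma)=a\}$, and write $K=\bigcap\gamma O$. As a commutative ring, $C(K,\mathbb Z)$ is presented by the $e_{\gamma,a}$ subject to two families of relations: for each $\gamma$ they are orthogonal idempotents with sum $1$, and the translates of the polynomial representing $1-e_O$ vanish.

Let $C$ be the quotient of $C(K,\mathbb Z)[z_v\mid v\in\Gamma\times J]$ by the relations
$$z_{E(\gamma,k)}=0\quad\text{for all kinds }k,\qquad(1-e_{\gamma,a})z_v=0\quad\text{for }v\in\{\gamma\}\times J_a .$$
This is a finitely presented commutative $\Gamma$-ring. It is graded by degree in the $z_v$, with degree zero part $C(K,\mathbb Z)$.

The quotient of $C$ by the idempotents $e_V$ with $x\notin V$ is $\mathbb Z[\mathcal H_x]$. An element vanishing in this quotient is annihilated by some $e_V$ with $x\in V$. By compactness, $C$ embeds in $\prod_x\mathbb Z[\mathcal H_x]$. Each factor has a basis of monomials, so $C$ is torsion-free.

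**Step 3: rigidity.** Let $\theta$ be an isomorphism as in the statement, and form the abstract disjoint unions $Y=\bigsqcup V_p$ and $Y'=\bigsqcup V'_q$. In both rings squaring is additive and doubles degrees, so all idempotents have degree zero. Thus $\theta$ induces a homeomorphism $h:Y\to Y'$, and isomorphisms $\mathbb F_2[\mathcal H_x]\to\mathbb F_2[\mathcal H_{h(x)}]$ for $x\in Y$.

By Lemma 3.1 and (3.1), the isomorphism at $x$ sends $z_{(1,0)}$ to some $z_{(\eta(x),0)}$ modulo $\mathfrak m^2$, and $h(x)=\eta(x)x$ as points of $K$. Write $\theta(z_{(1,0)})$ as a polynomial with locally constant coefficients on $Y'$. Then $\eta(x)$ is the unique $\eta$ for which the coefficient of $z_{(\eta,0)}$ is non-zero at $h(x)$. Hence $\eta(x)$ is locally constant.

So $Y$ has a finite clopen partition in which each part lies in one $V_p$ and is carried by $h$ into one $V'_q$ by a single element of $\Gamma$. Adding the measures of the parts gives the result. ∎

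## 4. Central embeddings in finitely presented rings

Let $L$ be the Leavitt ring, with generators $s_0,s_1,s_0^*,s_1^*$ and relations
$$s_i^*s_j=\delta_{ij},\qquad s_0s_0^*+s_1s_1^*=1 .$$
For a binary word $\alpha=i_1\cdots i_n$, put $s_\alpha=s_{i_1}\cdots s_{i_n}$ and $s_\alpha^*=s_{i_n}^*\cdots s_{i_1}^*$. The ring $L$ is torsion-free, with the standard $\mathbb Z$-basis of elements $s_\alpha s_\beta^*$ for which $\alpha$ and $\beta$ do not both end in $1$.

**Theorem 4.1.** *Let $\Gamma$ be a finitely presented group and $C$ a torsion-free finitely presented commutative $\Gamma$-ring. There are a torsion-free finitely presented ring $\Lambda$, and a module $N=R/\mathfrak a$ over $R=\Lambda\otimes L$ with $\mathfrak a$ a finitely generated left ideal, such that:*

*(i) $C$ is a subring of the centre of $\Lambda$;*

*(ii) the action of $\Gamma$ on $C$ extends to $\Lambda$, hence to $R$, and $\Gamma$ acts additively on $N$ with $\gamma(rn)=\gamma(r)\gamma(n)$;*

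*(iii) $2N=0$, and the natural map $C/2C\to\operatorname{End}_R(N)$ is an isomorphism.*

*Proof.* **Step 1: a monoid of endomorphisms.** Let $I=\mathbb N\times\{1,2,3\}$, and write $n$ for $(n,1)$. Let $H$ be Houghton's group of permutations of $I$ that are eventually translations on each of the three rays. It is finitely presented [4] and 2-transitive.

Add a point $*$ fixed by $H$. Define maps $u,\sigma,\omega$ of $I\cup\{*\}$, fixing $*$ and the second and third rays, by
$$u(n)=n+1,\qquad\sigma(n+1)=\omega(n+1)=n,\qquad\sigma(0)=0,\qquad\omega(0)=* .$$
Transport along $u$ gives an isomorphism $h\mapsto h^+$ from $H$ onto the stabiliser of $0$.

Let $W=\Gamma^{(I)}\rtimes H$, and write $\gamma_t$ for $\gamma$ in coordinate $t$. Cornulier [8] proved that a permutational wreath product of finitely presented groups is finitely presented if the action has finitely generated point stabilisers and finitely many orbits on pairs. So $W$ is finitely presented. Extend $h\mapsto h^+$ to an endomorphism of $W$ by $\gamma_t^+=\gamma_{u(t)}$. Its image $W^+$ is finitely generated and commutes with every $\gamma_0$.

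Let $\rho\in H$ interchange $0$ and $1$, and let $\kappa\in H$ be the cycle $0\mapsto2\mapsto1\mapsto0$. Introduce the abbreviations
$$u^+=\rho u,\qquad\sigma^+=\rho\sigma\kappa,\qquad\omega^+=\omega\rho .$$
As maps, these all fix $0$. Let $\mathcal S$ be the abstract monoid generated by $W$ and $u,\sigma,\omega$, subject to:

- **M1** $uw=w^+u$, $\ \omega w^+=w\omega$ and $\sigma w^{++}=w^+\sigma$, for $w\in W$;
- **M2** $\sigma\gamma_0\gamma_1=\gamma_0\sigma$, for $\gamma\in\Gamma$;
- **M3** $\omega u=\sigma u=1$ and $\omega\sigma=\omega\omega$;
- **M4** $ux=x^+u$ and $\omega x^+=x\omega$, for $x\in\{u,\sigma,\omega\}$.

It suffices to impose M1 and M2 on generators, so $\mathcal S$ is finitely presented.

Let $T=\bigotimes_{t\in I\cup\{*\}}C$, the direct limit of the finite tensor products, and write $c_t$ for $c$ in factor $t$. A self-map $x$ of $I\cup\{*\}$ induces the ring endomorphism $c_t\mapsto c_{x(t)}$, and $\gamma_t$ acts by $\gamma$ on factor $t$. These endomorphisms satisfy M1–M4, so $\mathcal S$ acts on $T$.

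Define $\Lambda$ to be the skew monoid ring
$$\Lambda=\bigoplus_{x\in\mathcal S}Tx,\qquad(fx)(f'x')=f\,x(f')\,xx' .$$
It is torsion-free because $T$ is. Identify $C$ with the factor at $*$. This factor is fixed pointwise by $\mathcal S$, which gives (i).

**Step 2: a finite presentation.** Let $\Delta$ be the generating set in a finite presentation of the $\Gamma$-ring $C$. Let $\widetilde\Lambda$ be the ring generated by the monoid $\mathcal S$ and symbols $b_0$ $(b\in\Delta)$, subject to the following relations. Here $b_1=\rho b_0\rho^{-1}$ and $b_2=\kappa b_0\kappa^{-1}$.

- **R1** $b_0$ commutes with $W^+$ and with $b'_1$, for $b,b'\in\Delta$;
- **R2** $ub_0=b_1u$, $\ \omega b_1=b_0\omega$, $\ \sigma b_0=\sigma b_1=b_0\sigma$ and $\sigma b_2=b_1\sigma$;
- **R3** one relator from each defining orbit of $C$ vanishes, with $\gamma b$ replaced by $\gamma_0b_0\gamma_0^{-1}$ and the factors of each monomial placed in some fixed order.

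The ring $\widetilde\Lambda$ is finitely presented and maps naturally to $\Lambda$. We construct an inverse in the next two steps.

**Step 3: the factors indexed by $I$.** Let $D$ be the free associative ring on the symbols $\gamma b$. Define a homomorphism $f\mapsto f_0$ from $D$ to $\widetilde\Lambda$ by $\gamma b\mapsto\gamma_0b_0\gamma_0^{-1}$. Its image commutes with $W^+$. We may therefore define $f_t=hf_0h^{-1}$, using any $h\in H$ with $h(0)=t$. Then
$$hf_th^{-1}=f_{h(t)},\qquad\gamma_tf_t\gamma_t^{-1}=(\gamma f)_t,$$
and $\gamma_{t'}$ commutes with $f_t$ for $t'\ne t$.

Conjugating $b_0b_1'=b_1'b_0$ by $W$ and using 2-transitivity, we see that $f_t$ commutes with $f'_{t'}$ whenever $t\neq t'$. We claim also that
$$xf_t=f_{x(t)}x\qquad\text{for }x\in\{u,\sigma,\omega\},\ t\in I,\ (x,t)\neq(\omega,0). \tag{4.1}$$
It suffices to take $f=\gamma b$. For $w\in W$, M1 and R2 give
$$\begin{aligned}
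u\,(wb_0w^{-1})&=\big(w^+b_1(w^+)^{-1}\big)\,u,\\
\omega\,\big(w^+b_1(w^+)^{-1}\big)&=(wb_0w^{-1})\,\omega,\\
\sigma\,\big(w^{++}b_2(w^{++})^{-1}\big)&=\big(w^+b_1(w^+)^{-1}\big)\,\sigma .
\end{aligned}$$
Taking $w=h\gamma_0$ covers every case except $x=\sigma$ and $t\in\{0,1\}$. In those cases write $(\gamma b)_t=(\gamma_0\gamma_1)b_t(\gamma_0\gamma_1)^{-1}$ and use M2 and R2. This proves (4.1).

Now, as in the Eckmann–Hilton argument,
$$f_0f_0'\sigma=\sigma f_0f_1'=\sigma f_1'f_0=f_0'f_0\sigma .$$
Multiplying on the right by $u$ gives $f_0f_0'=f_0'f_0$. Together with R3 and its conjugates, this shows that each map $f\mapsto f_t$ factors through $C$.

**Step 4: the central factor.** For $c\in C$, define $c_*=\omega c_0u$ in $\widetilde\Lambda$. Let $x$ be an element of $W$, one of $u,\sigma,\omega$, or a symbol $b_0$; in the last case put $x^+=b_1$. In every case
$$x\omega=\omega x^+,\qquad x^+u=ux,\qquad x^+c_0=c_0x^+ .$$
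The first two equations are defining relations, and the third follows from Step 3. Hence
$$xc_*=\omega x^+c_0u=\omega c_0ux=c_*x,$$
so $c_*$ is central. By M3 and (4.1),
$$\omega c_0=\omega c_0\sigma u=\omega\sigma c_0u=\omega\omega c_0u=\omega c_*=c_*\omega,$$
which is the missing case of (4.1). It follows that $(cc')_*=c_*\omega c_0'u=c_*c_*'$. Also $c\mapsto c_*$ is additive and $1_*=1$.

We have obtained a homomorphism $T\to\widetilde\Lambda$ satisfying $xf=x(f)x$ for all $x\in\mathcal S$ and $f\in T$. It extends to a homomorphism $\Lambda\to\widetilde\Lambda$. Both composites with the natural map fix all generators, since $\omega c_0u=c_*$ also holds in $\Lambda$. Thus $\Lambda$ is finitely presented.

**Step 5: the action and the module.** Let $\eta\in\Gamma$ act on every factor of $T$ simultaneously, including the factor at $*$. Let it act on $\mathcal S$ by $\gamma_t\mapsto(\eta\gamma\eta^{-1})_t$, fixing $H$, $u$, $\sigma$ and $\omega$. This preserves M1–M4, and $\eta(x(f))=\eta(x)(\eta f)$. So $\Gamma$ acts on $\Lambda$, extending its action on $C$.

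The ring $T$ is a left $\Lambda$-module via $(fx)\cdot f'=f\,x(f')$. It is the quotient of $\Lambda$ by the left ideal generated by the elements $x-1$, where $x$ runs through a finite generating set of $\mathcal S$.

Let $P$ be the $\mathbb F_2$-space with basis the eventually zero binary sequences. It is an $L$-module (a Chen module [6]): $s_i$ prefixes $i$, while $s_i^*$ deletes an initial $i$ and gives $0$ if there is none. We have $P\cong L/(2L+L(s_0-1))$. Indeed, the generator $v$ of this quotient satisfies $s_0v=s_0^*v=v$ and $s_1^*v=0$. So the quotient is spanned by the $s_\alpha v$ with $\alpha$ not ending in $0$, and these correspond bijectively to the basis of $P$.

Put $N=(T/2T)\otimes P$. This is the quotient of $R$ by the left ideal generated by $2$, $s_0-1$ and the finitely many $x-1$. Letting $\Gamma$ act trivially on $P$ gives (ii).

The endomorphisms of $N$ correspond to its elements fixed by $\mathcal S$ and $s_0$. Those fixed by $s_0$ lie in $(T/2T)\otimes v$. Choose a basis of $C/2C$ containing $1$; if $C/2C=0$ there is nothing to prove. The group $H$ permutes the resulting tensor basis of $T/2T$, and a basis element has finite orbit only if all its factors indexed by $I$ equal $1$. So the fixed elements are exactly the $c_*\otimes v$ with $c\in C/2C$. This proves (iii). ∎

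## 5. Steinberg groups and their modules

### 5.1. Definitions and finite presentation

Write $\operatorname{St}(R)$ for the Steinberg group $\operatorname{St}_4(R)$. It has generators $x_{ij}(r)$, for $r\in R$ and distinct $i,j\in\{1,2,3,4\}$, and relations
$$\begin{aligned}
x_{ij}(r)x_{ij}(s)&=x_{ij}(r+s),\\
[x_{ij}(r),x_{jk}(s)]&=x_{ik}(rs)&&(i\ne k),\\
[x_{ij}(r),x_{kl}(s)]&=1&&(j\neq k,\ i\neq l).
\end{aligned}$$
It is perfect, and $x_{ij}(r)\mapsto1+re_{ij}$ defines a map $g\mapsto\bar g$ onto the elementary group $E_4(R)$. Krstić and McCool [14, Theorem 3] proved that *$\operatorname{St}_n(R)$ is finitely presented whenever $R$ is finitely presented and $n\geq4$.*

For a left $R$-module $N$, put
$$G(R,N)=N^4\rtimes\operatorname{St}(R).$$
Since $E_4(R)$ generates the ring $M_4(R)$, the $\operatorname{St}(R)$-submodules of $N^4$ are its $M_4(R)$-submodules.

For an idempotent $e$, let $\operatorname{St}[e]$ be the subgroup generated by the $x_{ij}(r)$ with $r\in eRe$. Let $\operatorname{St}^{(k)}$ be the subgroup generated by the $x_{ij}(r)$ with $i,j\ne k$. We label two standard facts for later use.

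- **S1** $\operatorname{St}[e]$ commutes with $\operatorname{St}[1-e]$.

This is immediate from the relations, except for pairs $x_{ij}(r)$, $x_{ji}(s)$. For those, write $x_{ij}(r)=[x_{ik}(r),x_{kj}(e)]$.

- **S2** For a column $v$ and a row $w$ with $v_k=w_k=0$, put $x_{\bullet k}(v)=\prod_{i\ne k}x_{ik}(v_i)$ and $x_{k\bullet}(w)=\prod_{j\ne k}x_{kj}(w_j)$. If $g\in\operatorname{St}^{(k)}$, then
$$g\,x_{\bullet k}(v)\,g^{-1}=x_{\bullet k}(\bar gv),\qquad g\,x_{k\bullet}(w)\,g^{-1}=x_{k\bullet}(w\bar g^{-1}).$$

This is checked on generators; see [16, §5].

By S1, $\operatorname{St}$ preserves finite direct products. Hence
$$G(R\times R',N\times N')\cong G(R,N)\times G(R',N'). \tag{5.1}$$

**Lemma 5.1.** *If $R$ is finitely presented and $\mathfrak a$ is a finitely generated left ideal, then $G(R,R/\mathfrak a)$ is finitely presented.*

*Proof.* The subgroup $\mathfrak a^4$ of $G(R,R)$ is the normal closure of finitely many elements, so we may take $\mathfrak a=0$.

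Let $H_i$ be generated by the $x_{kl}(r)$ with $l\neq i$. The Steinberg relations show that it suffices to let $r$ run through $1$ and a finite generating set of $R$. So we obtain a finitely presented group $\widetilde G$ by adjoining $v_1,\ldots,v_4$ to $\operatorname{St}(R)$, with relations
$$[v_i,H_i]=1,\qquad[v_i,v_j]=1,\qquad[x_{ij}(1),v_j]=v_i .$$
It maps to $G(R,R)$, sending the $v_i$ to the standard basis.

For distinct $i,j,k$, conjugate $v_j=[x_{jk}(1),v_k]$ by $x_{ij}(r)$. Using $[ab,c]=a[b,c]a^{-1}[a,c]$, we get
$$[x_{ij}(r),v_j]\,v_j=[x_{ik}(r)x_{jk}(1),v_k]=v_j\,[x_{ik}(r),v_k].$$
As $v_j$ commutes with the last commutator, $v_i(r):=[x_{ij}(r),v_j]$ is independent of $j\ne i$.

Choosing $j\notin\{i,l\}$ shows that $v_i(r)$ commutes with each $v_l$. If $l\ne i$, choosing $j\notin\{i,k,l\}$ shows that it commutes with $x_{kl}(s)$. Hence it commutes with every $v_k(s)$, and the commutator identity gives $v_i(r+s)=v_i(r)v_i(s)$. Finally, for distinct $i,j,k$,
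$$x_{ki}(s)\,v_i(r)\,x_{ki}(s)^{-1}=[x_{kj}(sr)x_{ij}(r),v_j]=v_i(r)\,v_k(sr).$$
So $(r_i)\mapsto\prod v_i(r_i)$ extends to a homomorphism $G(R,R)\to\widetilde G$, inverse to the map above. ∎

### 5.2. Recovering the module

The factor $L$ in Theorem 4.1 is included for the sake of the next result.

**Proposition 5.2.** *If $R=\Lambda\otimes L$ for some ring $\Lambda$, then the kernel of $\operatorname{St}(R)\to E_4(R)$ is central.*

*Proof.* Identify clopen subsets of $\{0,1\}^{\mathbb N}$ with idempotents of $R$, the cylinder of $\alpha$ corresponding to $s_\alpha s_\alpha^*$. Write $|E|$ for the uniform probability measure of $E$. Let $z=g_m\cdots g_1$ lie in the kernel, where $g_p=x_{i_pj_p}(r_p)$.

**Step 1.** Each $r_p$ is a finite sum of elements $a\otimes s_\alpha s_\beta^*$. We have $s_\alpha s_\beta^*E=E''s_\alpha s_\beta^*$, where $E''=\{\alpha\xi\mid\beta\xi\in E\}$, and there is a similar formula on the other side. So there is a constant $c\ge1$ with the following property: every clopen $E$ lies in a clopen $E'$ such that $|E'|\le c|E|$ and $r_pE,\,Er_p\in E'RE'$ for all $p$.

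Let $E_0$ be any clopen set with $|E_0|<c^{-m}$, and put $E_p=E'_{p-1}$. Then $E:=E_m$ is a proper subset. Write $r_p=r_p'+r_p''$, where
$$r_p''=(1-E_{p-1})r_p(1-E_{p-1}),\qquad r'_p\in E_pRE_p .$$
Correspondingly $g_p=h_pk_p$, with $h_p\in\operatorname{St}[E_p]$ and $k_p\in\operatorname{St}[1-E_{p-1}]$. By S1, $k_p$ commutes with $h_1,\ldots,h_{p-1}$. Therefore
$$z=hk,\qquad h\in\operatorname{St}[E],\quad k\in\operatorname{St}[1-E_0].$$
Since $\bar h=\bar k^{-1}$, the matrix $\bar h$ fixes all columns and rows with entries in $E_0RE_0$.

**Step 2.** Choose $\alpha$ whose cylinder is disjoint from $E$. Put $y=s_\alpha E$ and $y^*=Es_\alpha^*$, so that $y^*y=E$ and $Ey=y^*E=0$. Let $w=x_{34}(y)x_{43}(-y^*)x_{34}(y)$. In coordinates $3$ and $4$,
$$\bar w=\begin{pmatrix}1-yy^*&y\\-y^*&1-E\end{pmatrix},\qquad\bar w^{-1}=\begin{pmatrix}1-yy^*&-y\\y^*&1-E\end{pmatrix}.$$
If a column has entries in $ERE$, its image under $\bar w$ has fourth entry $0$. The same holds for rows and $\bar w^{-1}$. The group $\operatorname{St}[E]$ is generated by the $x_{i1}(r)$ and $x_{1i}(r)$ with $r\in ERE$. So S2, applied with $k=1$, gives $h':=whw^{-1}\in\operatorname{St}^{(4)}$.

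Let $a\in E_0RE_0$. The matrix of $h'$ fixes the column $(a,0,0,0)^{\mathsf T}$ and the row $(0,E_0,0,0)$, since both $\bar h$ and $\bar w$ do. By S2, $h'$ commutes with $x_{14}(a)$ and $x_{42}(E_0)$, and hence with their commutator $x_{12}(a)$. Both $w$ and $k$ also commute with $x_{12}(a)$, so $z$ does.

**Step 3.** By symmetry of the indices, $z$ commutes with every $x_{ij}(a)$ such that $a\in E_0RE_0$ and $|E_0|<c^{-m}$. Every $r\in R$ is a sum of such elements $a$, namely of the $s_\alpha s_\alpha^*\,r\,s_\beta s_\beta^*$ with $\alpha,\beta$ of a fixed large length. Thus $z$ is central. ∎

**Theorem 5.3.** *Let $R=\Lambda\otimes L$ with $\Lambda$ torsion-free, and let $N$ be a left $R$-module with $2N=0$. Then the abstract group $G=G(R,N)$ determines the ring $\operatorname{End}_R(N)$ up to isomorphism.*

*Proof.* We claim that $N^4$ is generated by the subgroups $[G,D]$, where $D$ runs through the normal subgroups of $G$ of exponent dividing $2$. One such subgroup is $N^4$, and $[G,N^4]=N^4$. So it remains to show that $[G,D]\subseteq N^4$ for every such $D$.

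Let $g$ lie in the image of $D$ in $E_4(R)$. Then $g^2=1$ and $g$ commutes with its conjugates. Take $\xi=re_{ij}$ with $i\ne j$, and put $d=\xi g-g\xi$. Then $g$ commutes with
$$(1+\xi)g(1-\xi)-(1-\xi)g(1+\xi)=2d .$$
But $g^2=1$ gives $gd=-dg$, so $4dg=0$. As $R$ is torsion-free, $d=0$. Hence $g$ is central in $E_4(R)$.

Now let $g$ lie in the image of $D$ in $\operatorname{St}(R)$. By Proposition 5.2, the map $x\mapsto[x,g]$ takes values in the centre of $\operatorname{St}(R)$, and so is a homomorphism. It is trivial because $\operatorname{St}(R)$ is perfect. This proves the claim.

Thus $G$ determines the subgroup $N^4$, and hence the ring of its endomorphisms that commute with conjugation by $G$. This ring is $\operatorname{End}_{M_4(R)}(N^4)\cong\operatorname{End}_R(N)$. ∎

## 6. Existence conditions

### 6.1. The representation theorem

**Theorem 6.1.** *For a commutative monoid $M$ with a given generating sequence, the following are equivalent:*

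*(i) $M$ is conical and recursively presented;*

*(ii) $M$ is represented by groups given by a computable sequence of finite presentations.*

*In this case the groups corresponding to all the elements of $M$ can be taken to be direct factors of one finitely presented group.*

*Proof.* (ii)⇒(i). A direct product is trivial only if its factors are, so $M$ is conical. Isomorphism of finitely presented groups is r.e., by Tietze transformations, so $M$ is recursively presented.

(i)⇒(ii). Take $\Gamma$, $K$, $(U_i)$ and $\nu$ from Theorem 2.5, then $C$ from Theorem 3.2, and then $\Lambda$, $R$ and $N$ from Theorem 4.1. For clopen $V\subseteq K$, the idempotent $e_V$ is central in $R$. Put
$$G_V=G(e_VR,\,e_VN).$$
The ring $e_VR\cong R/(1-e_V)$ is finitely presented, so $G_V$ is finitely presented by Lemma 5.1. By (5.1) and Theorem 4.1(ii),
$$G_\emptyset=1,\qquad G_{V\sqcup V'}\cong G_V\times G_{V'},\qquad G_{\gamma V}\cong G_V .$$
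So $V\mapsto[G_V]$ is a $\Gamma$-invariant measure, with values in the monoid of isomorphism types of finitely presented groups. By Theorem 2.5(i), $m_i\mapsto[G_{U_i}]$ is a homomorphism on $M$.

Suppose that $G_{U_i}\cong G_{U_j}$. We have $e_VR=(e_V\Lambda)\otimes L$ with $e_V\Lambda$ torsion-free, and $e_VN$ has endomorphism ring $e_V(C/2C)$. Theorem 5.3 therefore gives
$$e_{U_i}(C/2C)\cong e_{U_j}(C/2C).$$
Then $\nu(U_i)=\nu(U_j)$ by Theorem 3.2, and $m_i=m_j$ by Theorem 2.5(ii). So the homomorphism is injective.

Each $G_V$ is a direct factor of $G_K$, and the complementary factor $G_{K-V}$ is the normal closure of $x_{12}(1-e_V)$. From a description of $V$ we can compute $e_V$ in terms of the generators of $R$, using
$$(\gamma b)_*=\omega\gamma_0b_0\gamma_0^{-1}u .$$
The Steinberg relations then express $x_{12}(1-e_V)$ effectively as a word in a fixed finite generating set of $G_K$. Adding this word to a fixed finite presentation of $G_K$ gives a presentation of $G_V$. Hence the presentations of the $G_{U_i}$ form a computable sequence. ∎

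### 6.2. Consequences

**Corollary 6.2.** *For every finitely generated commutative semigroup $S$ there are pairwise non-isomorphic, non-trivial, finitely presented groups $G_s$ $(s\in S)$ with $G_s\times G_t\cong G_{s+t}$.*

*Proof.* Adjoin a new zero to $S$. The resulting monoid is conical. It is recursively presented, since finitely generated commutative monoids are finitely presented (Rédei [19]). Apply Theorem 6.1. ∎

So every universal law satisfied by direct products of finitely presented groups, in the language of semigroups, follows from associativity and commutativity.

**Corollary 6.3.** *Let $a,d\geq1$. There is a non-trivial finitely presented group $G$ such that, for distinct $i,j\ge1$,*
$$G^i\cong G^j\iff i,j\geq a\ \text{ and }\ i\equiv j\pmod d .$$
*In particular, (1.1) and (1.2) have non-trivial finitely presented solutions.*

*Proof.* Apply Corollary 6.2 to $\langle s\mid as=(a+d)s\rangle$. For (1.1) take $a=d=1$, and for (1.2) take $a=1$ and $d=2$. ∎

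**Remark 6.4.** If $G$ satisfies (1.2), then $G$ and $G^2$ are non-isomorphic groups with isomorphic squares, and each is isomorphic to a direct factor of the other. So both of Kaplansky's test problems have negative answers for finitely presented groups.

**Corollary 6.5.** *There is a finitely presented group whose direct factors represent every recursively presented commutative semigroup.*

*Proof.* Enumerate all r.e. presentations of commutative semigroups, and adjoin a new zero to each semigroup. The direct sum of the resulting monoids is conical and recursively presented. Apply the last assertion of Theorem 6.1. ∎

Our non-trivial groups contain elements of order two, and the argument establishes no finiteness property beyond finite presentability.

**Question 6.6.** Does Corollary 6.2 hold with the groups required to be torsion-free, or of type $F_\infty$?
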